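\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\e{\mathbf{e}}
\def\sS{\mathsf{S}}
\def\sA{\mathsf{A}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\dist{\mathrm{dist}}
\def\proof{\noindent\textbf{Proof.} }
\def\qed{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The scaling limit of self-repelling fractional Brownian motion below the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Edwards model of a fractional Brownian motion in $\R^d$, $d\geq5$, has a scaling limit when $Hd$ is slightly smaller than the critical value $2$. The limit is not Gaussian, and it depends neither on the coupling constant nor on the regularization of the interaction.
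\end{abstract}

\noindent\textbf{AMS Classification:} 60G22, 60K35, 82B28, 82D60

\section{Introduction}

Fractional Brownian motion is a standard model for polymer chains with long range correlations. For a Hurst parameter $H\in(0,1)$ it is the centered Gaussian process $B$ in $\R^d$ with $B_0=0$, independent components, and $\E(B^i_t-B^i_s)^2=|t-s|^{2H}$. Following Edwards \cite{E65}, the excluded volume effect is described by the measure
\begin{equation}\label{Q}
dQ=\frac1Z\exp\Big(-\int_0^Tdt\int_0^tds\,u(B_t-B_s)\Big)\,d\mathbb P ,\qquad u\geq0 .
\end{equation}
For $u=gp_\varepsilon$, with $p_\varepsilon$ the heat kernel, the double integral is $g$ times the approximated self-intersection local time studied by Hu and Nualart \cite{HN}. Extending an argument of Varadhan \cite{V69}, Grothaus, Oliveira, da Silva and Streit \cite{GOSS} removed the regularization, at fixed $T$, for $Hd<1$, and for $Hd=1$ when $g$ is small.

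The question behind the model is the shape of a long polymer. Rescaling $[0,T]$ to $[0,1]$ multiplies $g$ by $T^{\alpha}$, where
\[
\alpha:=2-Hd .
\]
Below the critical dimension, that is for $\alpha>0$, long polymers are therefore a strong coupling problem. Renormalization group arguments predict a non-Gaussian limit which forgets the details of $u$; see \cite{DDG} for the perturbative theory.

For fractional Brownian motion the literature concerns the size of the polymer. Bornales, Oliveira and Streit \cite{BOS} proposed the Flory exponent $(2H+2)/(d+2)$. Chen, Kuzgun, Mueller and Xia \cite{CKMX} proved it for $d=1$. For $H<1/2$ and $Hd>1$ they placed the exponent between $1/d$ and $H+1/2$. The closest rigorous results on non-Gaussian fixed points treat other models. Mitter and Scoppola \cite{MS} consider a Gaussian chain repelled by a single impurity. Slade \cite{S} and Lohmann, Slade and Wallace \cite{LSW} obtain the susceptibility and the two-point function of a weakly self-avoiding Markov walk with long steps.

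In this paper we prove the prediction for $d\geq5$ and small $\alpha>0$ (Theorem \ref{T3}). As $T\to\infty$, the law of $(T^{-H}B_{Tt})_{0\le t\le1}$ under $Q$ converges to a non-Gaussian measure that depends only on $d$ and $H$. This holds for $u=gp_\varepsilon$ with any $g>0$ and any sufficiently small $\varepsilon$. In particular the size exponent is $H$, which is smaller than the Flory value. The admissible range of $\alpha$ is not explicit, and we do not prove that the limiting paths are simple.

The proof has two parts. Theorem \ref{T1} gives bounds that are uniform in the scale. Theorem \ref{T2} shows that one bounded quantity increases with $T$ and that its increments control the change of the whole measure. We use a finite range decomposition in the spirit of \cite{BGM}. The idea of treating an intersection probability as the running coupling is taken from \cite{A}, and the covering in Lemma \ref{thin} is related to that of Talagrand \cite{T}. The insertions with two windows are the dipoles of \cite{DDG}, and invariant cones are a standard tool of dynamics. Section 2 sets up the notation, Section 3 contains the theorems, and the Appendix contains the auxiliary estimates.

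\section{Preliminaries}

Let $d\geq5$ and $0<\alpha\le1/(10d)$, so that $H<2/5$. Constants $C,c$ depend only on $d$, unless subscripts indicate otherwise. The potential is even and continuous, with
\begin{equation}\label{u}
0\le u(y)\le g\,e^{-|y|^2/K},\qquad K\geq1 .
\end{equation}
We choose, in this order, a large multiple $L$ of $10$, a large integer $N$, a small $\eta\le L^{-10}$, an upper bound for $\alpha$, and an upper bound for $g$.

\step{Scales.} Let $\chi$ be the density of $\sum_{n\geq1}\omega_n/(2n^2)$, with $\omega_n$ independent and uniform on $[0,1]$. It is supported in $[0,1]$, and $|\chi^{(k)}|\le C^{k+1}k!^2$. For an $\R^d$-valued white noise $W$ and a suitable $c_H$, scaling shows that
\[
B_t=c_H\int_0^\infty\!\!\int_\R r^{H-1}\Big[\chi\Big(\frac{t-v}r\Big)-\chi\Big(\frac{-v}r\Big)\Big]W(dv,dr)
\]
is a fractional Brownian motion. A \emph{band} is the field obtained by restricting $r$ to an interval. If the interval is bounded by $R$, we omit the second term in the bracket. The band is then stationary, and its value at $t$ depends only on the noise at times $v\in[t-R,t]$.

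At \emph{level} $j$ we measure time in units of $\ell_j=L^j\ell_0$ and space in units of $\ell_j^H$, where $K^{1/2H}\le\ell_0\le LK^{1/2H}$. \emph{Blocks} are the intervals $[k,k+1]$, $k\in\mathbb Z$. Put $\rho=1/10$, and let $Y$, $\zeta$, $\Phi$ be the bands $(0,\rho]$, $(\rho,L\rho]$, $(\rho,\infty)$. We consider paths $x=Y+\phi$ with a smooth \emph{background} $\phi$. Primes refer to level $j+1$, where a background $\phi$ corresponds to the background $\phi+\zeta$ of level $j$.

We write $\|Y\|_k$ for the supremum of $|Y|$ on $[k,k+1]$, and
\[
|\phi|=\sup_{k\geq1,\,t}\frac{|\phi^{(k)}(t)|}{A_1^kk!^2},\qquad
[\phi]=\sup_{k\geq1,\,t}\frac{|\phi^{(k)}(t)|}{A_0^kk!^2},\qquad G=1+|\phi|^2 .
\]
Here $t$ ranges over the $2$-neighbourhood of the blocks under consideration. The small constant $A_0$ is fixed in Lemma \ref{smooth}. For large $A_1$, Sobolev's inequality shows that on one block $|\xi|$ has uniform Gaussian tails for all bands $\xi$ above $\rho$, also when the noise is restricted to a half-line. The same holds for $R^{1-H}[\xi]$ if $\xi$ is a band above $R\geq C$. A background of level $j+1$ satisfies, in the units of level $j$,
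\begin{equation}\label{sc}
|\phi|^2\le[\phi]^2\le CL^{2H-2}G' .
\end{equation}

The energy of a set $\cR$ of pairs $s<t$ is $U(\cR)=\iint_\cR u_j(x_t-x_s)$, with $u_j(y)=\ell_j^2u(\ell_j^Hy)$. A pair is \emph{short} if $t-s\le\rho$ and \emph{long} otherwise. For small $g$, and $\cR$ contained in a product of two blocks, (\ref{u}) gives at all levels
\begin{equation}\label{loc}
1-e^{-U(\cR)}\le C\exp\Big(-\tfrac18\inf_\cR|x_t-x_s|\Big),\qquad \int_{|y|>r}u_j\le C_{K,r}\,g .
\end{equation}

\step{Transfer operators.} Let $\mathcal F_k$ be generated by the noise of $Y$ before time $k$. The \emph{state} at $k$ is this noise in $[k-2\rho,k]$. We consider pairs $f=(f^\circ,f^\dagger)$, where $f^\circ$ is a function of the state and $f^\dagger\in\R$, with the norm $\max(\|f^\circ/V_k\|_\infty,|f^\dagger|)$. The weights $V_k\geq1$ are defined below.

Let $U_{a,b}$ be the energy of the short pairs with $a<t\le b$, and $U^\dagger_{a,b}$ the part with $s\geq a$. With constants $\lambda,\beta>0$ depending on the level, put
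\[
P_{a,b}[F]f=\lambda^{a-b}\Big(\E\big(Fe^{-U_{a,b}}f^\circ\,\big|\,\mathcal F_a\big),\ \beta^{-1}\E\big(Fe^{-U^\dagger_{a,b}}f^\circ\big)\Big).
\]
The second component describes a polymer with a \emph{free start} at $a$. We omit $F=1$ and write $P_k=P_{k,k+1}$, so that $P_{a,b}=P_a\cdots P_{b-1}$. Let
\[
\e=(1,0),\qquad \e^*f=f^\dagger,\qquad D=1-\e\e^*,\qquad z(a,b)=\e^*P_{a,b}\e .
\]
Inserting $\e\e^*$ between two blocks \emph{cuts} the polymer into two independent ones. The normalized partition function $z$ is an even function of the increments of $\phi$. In an estimate that involves $n$ blocks, $X\lesssim X'$ means that $X$ has norm at most $CX'e^{Cn\eta G}$.

A \emph{window} is an interval made of blocks, and a \emph{system} is a finite union of disjoint closed windows. Let $F\geq0$ depend on the noise in a system, including its left states. We freeze the noise of all windows but the last one, $[a,b]$, and apply
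\[
F\mapsto\|(P_{a,b}[F]V_b)^\circ/V_a\|_\infty .
\]
We repeat this with the preceding window, and so on, and call the result $\sS(F)$. At a free start the component $\dagger$ is used instead, and at the end of the polymer $V_b$ is replaced by $1$. The functional $\sS$ is monotone and sublinear, satisfies the Cauchy--Schwarz inequality, and is multiplicative over disjoint systems.

\step{Weights.} Fix a small $\theta=\theta(d)>0$. At level $0$ let $V_k=1+\theta e^{\|Y^k\|_k}$, where $Y^k$ is the part of $Y$ generated by the noise before $k$. For $k\in L\mathbb Z$ let $\zeta^k$ be the part of $\zeta$ generated by the noise before $k+1$. With suprema over $[k-2,\infty)$, and with level $j$ objects taken in the background $\phi+\zeta$, put
\begin{align*}
\Gamma_k&=\exp\big(|\zeta^k|^2/\log^2L\big)\big(1+\theta\exp(L^{-H}\|\zeta^k\|_\infty)\big),\\
\tilde V_k&=\big(1+(P_k\e)^\circ+V_k/4\big)\Gamma_k,\qquad V_k'=\E(\tilde V_k\,|\,\mathcal F'_k).
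\end{align*}
Then $V'_k$ depends only on the state at $k$ and on the increments of $\phi$ in the two adjacent blocks of level $j+1$.

Let $[a,b]$ consist of at most $100$ such blocks. Write $G$ for the background $\phi+\zeta$ and $G_\phi$ for $\phi$. Splitting $\zeta=\zeta^a+(\zeta-\zeta^a)$ gives
\begin{equation}\label{avg}
V_a\Gamma_b\,G^qe^{CL\eta G}e^{L^{-H}\|\zeta\|_\infty}\le C_q(\log L)^{2q}\,G_\phi^q\,e^{C'L\eta G_\phi}\,\tilde V_a\,\Theta .
\end{equation}
Here $\Theta$ depends only on the noise after $a+1$, and each of its moments is bounded as $L\to\infty$. Indeed, a maximum of $CL$ variables with Gaussian tails has a square of order $\log L$. At a free start we omit $V_a$ and replace $\tilde V_a$ by $\Gamma_a$, which also has bounded moments.

\section{Theorems and Proofs}

For blocks $I,J$ let $h_{IJ}=1-e^{-U(\cR)}$, where $\cR$ consists of the long pairs with one point in $I$ and the other in $J$.

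\begin{theorem}\label{T1}
Let $L$ be large and $\eta\le L^{-10}$. If $\alpha\le\alpha_0(L,\eta)$ and $g\le g_0(K,L,\eta)$, then $\lambda,\beta$ can be chosen so that, at every level and for every background,
\begin{gather}
\|P_k\|\le4e^{\eta G},\qquad \|P_k[e^{\|Y\|_k}]\|\le C_0e^{\eta G},\label{A1}\\
\|P_{k-1}DP_k\|\le\eta Ge^{\eta G},\qquad|z(k,k+1)-1|\le\eta Ge^{\eta G},\label{A2}\\
\sS(h_{IJ})\lesssim L^{-3}\eta G.\label{A3}
\end{gather}
Here $C_0=C_0(d)$. The system in (\ref{A3}) consists of $I$, $J$ and the block preceding each of them, unless it begins at a free start. Moreover $\lambda_1=\lambda'/\lambda^L$ and $\beta_1=\beta'/\beta$ are within $L^2\eta$ of $1$.
\end{theorem}

\proof At level $0$ take $\lambda=\beta=1$. Without interaction $P_{k-1}DP_k=0$ and $z=1$, so (\ref{A1}) and (\ref{A2}) hold for small $g$. Suppose they hold up to level $j$. Lemma \ref{contact} gives (\ref{A3}) at level $j$, and we pass to level $j+1$.

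Let $\Delta$ be the energy of the pairs with $\rho<t-s\le L\rho$ and $a<t\le b$. Let $\E'$ integrate $\zeta$, conditionally on the past of $a$ in the component $\circ$. Up to powers of $\lambda_1$ and $\beta_1$,
\[
P'_{a,b}(FV_b')=\E'P_{a,b}[Fe^{-\Delta}]\tilde V_b .
\]
We call an error \emph{negligible} if it is $\lesssim(L^{-1}\eta G+L^2\eta^2G^2)\Gamma_b$. By (\ref{avg}) and (\ref{sc}), its average has norm at most $L^{-1/10}\eta G'e^{\eta G'}$. If $|F|\le1$ and $b-a\le2L$, then by (\ref{A3}) it is negligible to remove from $\Delta$ any pairs with $s\geq a+1$, or any pairs at all after a free start.

\step{The first bound in (\ref{A2}).} Consider $[-L,L]$, and let $|F|\le1$ be a function of the new state at $L$. We keep only the part $\Delta_0$ of $\Delta$ with $t\le-L+2L\rho$. Put
\[
X=P_{-L,0}[e^{-\Delta_0}]\e,\qquad X^*=\e^*P_{0,L}[F]\tilde V_L .
\]
Let $X_0,X_0^*$ be the same expressions with $0$ replaced by $-L/2$ and $L/2$, respectively. Let $z_c=z(-2,2)-z(-2,0)z(0,2)$. Lemma \ref{chain} gives $X-X_0\lesssim L\eta G$ and $X^*-X_0^*\lesssim L\eta G\Gamma_L$. Inserting $1=\e\e^*+D$ at $0$, and then cuts at $\pm2$, it also gives
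\[
P_{-L,L}[Fe^{-\Delta_0}]\tilde V_L=XX^*+z_cX_0X_0^*+\mbox{negligible}.
\]
Since $\zeta$ has range $L\rho$, the variables $X_0,z_c,X_0^*$ are independent. So are $X_0$ and $X^*$, and so are $X$ and $X_0^*$. The covariance of $X$ and $X^*$ is therefore that of $X-X_0$ and $X^*-X_0^*$. Up to negligible errors the average is
\[
(1+\bar z_c(\phi))\,\E'X\;\E X^*,\qquad\bar z_c(\phi):=\E z_c(\phi+\zeta).
\]
Take $\beta_1=1/(1+\bar z_c(0))$. As $z_c$ is even and $z_c\lesssim\eta G$, Lemma \ref{smooth} gives
\begin{equation}\label{irr}
\bar z_c(\phi)-\bar z_c(0)\lesssim\eta[\phi]^2 .
\end{equation}
(For $[\phi]>1$ this is immediate.) By (\ref{sc}) this proves the bound, once $\lambda_1$ is known to be close to $1$.

\step{The second bound in (\ref{A2}).} By Lemma \ref{chain}, up to negligible errors the new partition function on $[0,L]$ is
\[
\lambda_1^{-1}\beta_1^{-1}\Big(1+\sum_{k<L}\E e_k(\phi+\zeta)\Big).
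\]
Choose $\lambda_1$ so that the new partition function equals $1$ for $\phi=0$. Each $e_k$ satisfies (\ref{irr}). The sum therefore changes by at most $CL^{2H-1}\eta G'e^{\eta G'}$, which suffices because $H<2/5$.

\step{The bounds (\ref{A1}).} Lemma \ref{chain} and the hypothesis give
\[
P_{0,L}\big(1+P_L\e+\tfrac14V_L\big)\le\big(3P_0\e+CL\eta GV_0\big)e^{CL\eta G}\le\tfrac{13}4\big(P_0\e+\tfrac14V_0\big)e^{C'L\eta G},
\]
and the component $\dagger$ is at most $\frac{13}4e^{C'L\eta G}$. We multiply by $\Gamma_L$ and split $\zeta$ as in (\ref{avg}). The factor depending on the noise after time $1$ has mean at most $1.1$, for small $\theta$ and large $L$. This gives the first bound. The second is Lemma \ref{descent} with $S=\emptyset$. \qed

We now rescale to $T=1$ and regard $Q$ as a law of the noise. Fix a nonzero function $\vartheta$ of Gevrey order $3/2$, supported in $(0,1)$, with $\int\vartheta=0$. Put
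\[
\mathcal X=\int_0^1\vartheta(t)B^1_t\,dt,\qquad\Upsilon=4\log Q(e^{\mathcal X})-\log Q(e^{2\mathcal X}).
\]
Note that $\Upsilon$ vanishes for every centered Gaussian law. Let $\partial$ denote the derivative when the unscaled potential $u$ varies in the direction of an even function $\dot u$.

\begin{theorem}\label{Th2}\label{T2}
There is $\alpha_d>0$ such that the following holds for $0<\alpha<\alpha_d$. For every $K$ there are $g_0>0$ and constants $T_\sigma,C_\sigma$, $\sigma>0$, with this property. If (\ref{u}) holds with $g\le g_0$, if $T\geq T_\sigma$, and if
\[
\int\dot u>0,\qquad|\dot u(y)|\le Ke^{-|y|^2/K}\int\dot u ,
\]
then $|\Upsilon|\le1$, $\partial\Upsilon>0$, and
\[
|\partial Q(\Psi)|\le C_\sigma\|\Psi\|_\infty\,\partial\Upsilon
\]
for every bounded function $\Psi$ of the noise with $r>\sigma$.
\end{theorem}

\proof We normalize $\int\dot u=1$ and choose $\ell_0$ so that $T=N\ell_{j_*}$ for some integer $j_*$. Let $U$ be the total energy and $\dot U$ the same integral for $\dot u$. All derivatives are covariances with $-\dot U$. We rewrite $\E(\dot Ue^{-U})$ level by level, for each fixed background. Put $q_1=1+1/(20d)$ and $q_2=1+1/(10d)$. Fix $\kappa=\kappa(d)>0$ so small that the moments of $e^{4\kappa|\zeta|^2}$ needed in H\"older's inequality with these exponents are bounded on systems of bounded length.

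\step{Step 1. Terms and families.} A \emph{term} is an expression $\E(\cI e^{-U(\cR)})$ of the following kind. The \emph{insertion} $\cI$ is a function of the noise and the background on a system $S$ in the polymer. For each \emph{gap} $\gamma$, that is, each component of the complement of $S$, a set $S_\gamma\subset S$ is given. The \emph{retained} set $\cR$ consists of all short pairs, all pairs with no point in $S$, and the pairs with one point in a gap $\gamma$ and the other in $S_\gamma$. Points of $\bigcup S_\gamma$ are \emph{visible}. A \emph{clean} term has the form $f(\phi)\E(e^{-U})$, where $f$ depends on the background on $S$.

Let $\dist$ be the largest distance between the values of $\phi$ at the left endpoints of the windows. Let $\cW=\exp(\frac12\sup|Y|)$, with the supremum over visible points. The norms are
\[
\|\cI\|=\sup_\phi\sS(|\cI|\cW)\,e^{\dist-\kappa G},\qquad\|f\|=\sup_\phi|f|\,e^{\dist-\kappa G}.
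\]
A window is \emph{anchored} if it contains an end of the polymer, and \emph{free} otherwise. A \emph{type} prescribes the lengths of the windows, which ones are anchored, the sets $S_\gamma$, and the insertion. It stands for the sum over all positions of the free windows that keep the windows in order, disjoint from each other and from the ends. The backgrounds near different windows are independent variables in the norms. A \emph{family} is a finite sum of types, and its norm is the sum of their norms. Clean types of the same shape are added as functions.

At each level we shall write
\begin{equation}\label{rep}
\E(\dot Ue^{-U})=\mbox{const}\cdot\E(e^{-U})+(\mbox{clean family }f)+(\mbox{family }\cT).
\end{equation}
Clean terms have at most two windows and other terms at most three, of total length at most $100$. Constants cancel in covariances, so clean functions on one window are taken modulo constants. All insertions will be invariant under translations of space and under a simultaneous change of sign of noise and background.

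At level $0$ we take $f=0$ and split $\dot U$ according to pairs of blocks, enlarging each block by one block on both sides. Then $\|\cT\|\le C_{K,L}$, by the Gaussian decay of $\dot u$ and the Gaussian tails of $Y$.

\step{Step 2. Two exact operations.} \emph{Transport} integrates $\zeta$ and reads a term at level $j+1$. A window whose left endpoint lies in the new block $[k,k+1)$ is replaced by $[k-2,k+3]$. Here and below, windows are clipped at the ends of the polymer and merged when they meet. Omitted pairs that are now short are restored and compensated in the insertion. Retained long pairs inside the new system are absorbed into the insertion. Thus $|\cI'|\le|\cI|e^{\Delta}$.

\emph{Cleaning} acts at a fixed level. Let $S^+$ be $S$ enlarged by two blocks on each side. Group the retained long pairs that touch $S^+$ by pairs of blocks $I\subset S^+$, $J\not\subset S$. Order the groups by the position of $J$, then of $I$, and write their weights as $1-h$. Then
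\begin{equation}\label{hit}
\prod(1-h)=1-\sum h\prod_{\rm earlier}(1-h).
\end{equation}
Each summand gives a term, called a \emph{hit}. Its system is $S^+\cup J$ enlarged by one block on each side, and the long pairs inside this system are absorbed into the insertion. Points of $S^+$ keep their visibility from gaps to the left of $J$ and lose it from gaps to the right.

In the remaining term no long pair touches $S^+$. Shrink the windows of $S^+$ by one block at each endpoint interior to the polymer. Let $f$ be the value of $\bigotimes\e^*P[\,\cdot\,]\e$ on $\cI$, for independent polymers on these windows, and write $\cI=f+(\cI-f)$.

The part $f$ is a clean term plus hits with insertion $f$, by (\ref{hit}) applied to all long pairs touching $S^+$. In the part $\cI-f$, the rest of the integrand sees the noise inside a window only through the state at its right endpoint. We may therefore replace $\cI-f$ by its conditional expectation $\tilde\cI$, under the weights of the short pairs, given the states at the interior endpoints of $S^+$. This \emph{remainder} is a term on $S^+$ with no visible points. We have
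\begin{equation}\label{rem}
f\lesssim\sS(|\cI|),\qquad\sS(|\tilde\cI|)\lesssim\eta G\,\sS(|\cI|).
\end{equation}
The first bound follows from Lemma \ref{chain}. For the second, $\tilde\cI$ times the kernel of $\bigotimes P$ on $S^+$ is the kernel of $\bigotimes P[\cI-f]$. Insert $1=\e\e^*+D$ at the endpoints of the shrunken windows. The contribution without $D$ contains the factor $f(1-\prod z)$. Every other contribution contains $PDP$, and the modulus of this kernel has the same operator norm. Now use (\ref{A2}).

One step of the recursion is as follows. Every term is transported. Clean terms are then cleaned once. A term of $\cT$ that has three windows after transport is left alone, and one with two windows is cleaned once. One with a single window is cleaned, and its hits from $\cI$ are cleaned again.

All choices depend only on the data inside the final windows and on their order. Hence families are mapped to families, and the bounds on the number and length of the windows are preserved.

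\step{Step 3. Estimates for one step.} Consider a term of $\cT$ on $S$ and a descendant $\cI'$ obtained by transport and at most two hits from $\cI$. Bound each factor $h$ by a sum over pairs $(I_0,J_0)$ of level $j$ blocks, with $I_0\subset I$ and $J_0\subset J$, and fix one summand. The \emph{sites} are the left endpoints of these blocks and of the windows of $S$. We link the sites of $S$ to each other, and $I_0$ to $J_0$.

Let $\varphi=\phi+\zeta$, and let $\Sigma$ be the sum of $|\varphi(k)-\varphi(k')|$ over the links. The links connect the new windows, so
\[
\dist'\le L^{-H}\Big(\Sigma+C\max_{\rm sites}|\zeta|\Big)+C\sqrt{G'} .
\]
By (\ref{loc}) each hit supplies exponential decay along its link. The cost is $e^{C\sqrt G}$ and a factor $e^{\sup|Y|/8}$ on the visible part of each of its two blocks. On $S$ these factors, and the new weight $\cW'^2$, are dominated by $\cW$. Elsewhere they are controlled by (\ref{A1}). Lemma \ref{descent}, H\"older's inequality and (\ref{sc}) give
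\begin{equation}\label{B}
\sS'(|\cI'|\cW'^2)\,e^{2\dist'}\le C\|\cI\|\,e^{\kappa G'/4}\,\|e^{-c\Sigma}\|_{L^{q_2}(\zeta)} .
\end{equation}
In particular all transported and intermediate terms have total norm at most $C_L\|\cI\|$. By (\ref{rem}), the clean outputs have norm at most $C_L\|\cI\|$ and the remainders at most $C_L\eta\|\cI\|$.

Suppose that some $I_0$ is at distance at least $3$ from $S$. The block $J_0$ always is. Then (\ref{A3}), the multiplicativity of $\sS$ and Lemma \ref{descent} give
\[
\sS'(|\cI'|)\le C\eta\|\cI\|e^{\kappa G'/4}.
\]
By (\ref{B}) and the Cauchy--Schwarz inequality, such summands have total norm at most $C_L\eta^{1/2}\|\cI\|$. The same argument applies to all hits whose insertion is a function of the background alone, since then no window of noise has to be avoided.

In the remaining final terms every $I_0$ is close to $S$. Up to $C\sqrt G$, the sum $\Sigma$ then controls the increments of $\varphi$ between consecutive sites $k_1\le k_2\le\cdots$. Given the noise before $k_i<k_{i+1}$, each component of $\zeta(k_{i+1})$ has variance at least $c\min(k_{i+1}-k_i,L)^{2H}$. The last factor in (\ref{B}) may therefore be replaced by
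\begin{equation}\label{gaps}
C\prod_i\min(1+k_{i+1}-k_i,L)^{-Hd/q_2},\qquad Hd/q_2>1.9 .
\end{equation}
Each $J_0$ is at distance at least $L$ from $S$ and from an earlier $J_0$, because $J$ lies outside the system being cleaned. By the rule of Step 2, three of the at most seven sites are thus at mutual distance at least $L$. So two of the differences in (\ref{gaps}) are at least $L/7$. For fixed new windows each site has at most $100L$ positions, and the sum of (\ref{gaps}) over them is at most $CL\,(L^{-0.9})^2$.

Finally, let $\cL$ send a clean term to $\E f(\phi+\zeta)$, on the system obtained by transport and enlargement. By Lemma \ref{chain} and (\ref{A3}), the clean output of a clean term differs from this by at most $C_L\eta^{1/2}\|f\|$. Altogether,
\begin{equation}\label{rec}
\|\cT'\|\le\tfrac12\|\cT\|+C_L\eta^{1/2}\|f\|,\qquad\|f'-\cL f\|\le C_L\big(\|\cT\|+\eta^{1/2}\|f\|\big).
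\end{equation}

\step{Step 4. The linear map.} For a clean type with two free windows define the \emph{mass}
\[
\mu(f)=\int_{\R^d}dy\;\E f(\Phi^1,\Phi^2+y).
\]
Here $\Phi^1,\Phi^2$ are independent copies of $\Phi$, each vanishing at the left endpoint of its window. Other clean types have mass $0$. Then $|\mu(f)|\le C\|f\|$. A new position comes from $L^2$ old ones, and $dy$ scales by $L^{-Hd}$, so
\begin{equation}\label{mass}
\mu(\cL f)=L^\alpha\mu(f).
\end{equation}
We may assume $L^\alpha\le2$. We claim that, in an equivalent norm,
\begin{equation}\label{lin}
\|\cL f\|\le\tfrac12\|f\|+C_L|\mu(f)| .
\end{equation}

There are three classes of clean types: two free windows, two windows of which at least one is anchored, and one window. The map $\cL$ sends each class into itself and the later ones, with norm at most $C_L$. If we give the later classes sufficiently small weights, it suffices to treat the three diagonal parts. The change of norm affects only the constants $C_L$ in (\ref{rec}).

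On one window $f$ is even. Lemma \ref{smooth} and (\ref{sc}) bound $\E f(\phi+\zeta)-\E f(\zeta)$ by $CL^{2H-2}\|f\|e^{\kappa G'}$, and there are at most $CL$ positions. For anchored pairs there are also at most $CL$ positions, each with the factor $L^{-1.9}$ from (\ref{gaps}).

It remains to treat free pairs, with left endpoints $k,k'$ in different new windows. Let $\|f\|=1$. Split $\zeta=\zeta_1+\zeta_2$ into the bands below and above $R=\sqrt L$. Let $f_1(y)$ be the mean of $f$ in the background $\zeta_1$, with $y$ added on the second window. Then $\int|y||f_1|\le CR^H$. Lemma \ref{smooth}, applied to the bands above $R$, gives $\int f_1=\mu(f)+O(R^{H-1})$.

We may assume $[\phi]\le1/2$, since otherwise $e^{\kappa G'/4}$ exceeds every power of $L$. For the same reason we may neglect the event $[\zeta_2]>1/2$, whose probability is smaller than every power of $1/L$. Put $\psi=\phi+\zeta_2$. Lemma \ref{smooth} and H\"older's inequality give
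\[
\big|\E f(\phi+\zeta)-\E f_1(\psi(k')-\psi(k))\big|\le CR^{H-1}L^{-Hd/q_2}e^{\kappa G'/4}.
\]
The density $p$ of $\zeta_2(k')-\zeta_2(k)$ is Gaussian with variance of order $L^{2H}$, and it does not depend on $f$. Hence
\[
\E f(\phi+\zeta)=\mu(f)\,p(\phi(k')-\phi(k))+O\big(L^{-Hd-H/2}e^{\kappa G'/4}\big).
\]
On the other hand, (\ref{B}) and (\ref{gaps}) bound the left side by $CL^{-Hd/q_2}e^{-2\dist'+\kappa G'/4}$, and $Hd/q_2\geq Hd-H/8$. We add the types in both estimates, take the geometric mean, and sum over the $L^2$ positions. The result is
\[
C\big(L^{H/8}|\mu(f)|\,\|f\|\big)^{1/2}+CL^{-3H/16}\|f\| ,
\]
which proves (\ref{lin}).

\step{Step 5. An invariant cone.} By (\ref{rec}), (\ref{mass}) and (\ref{lin}), there is $C_1=C_1(L)$ such that for small $\eta$ the conditions
\begin{equation}\label{cone}
\mu(f)>0,\qquad\|f\|\le C_1\mu(f),\qquad\|\cT\|\le\eta^{1/4}\mu(f)
\end{equation}
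are preserved by each step, and $\mu(f')\geq\mu(f)/2$. We may take $C_1$ to be four times the constant in (\ref{lin}).

To enter this cone, let $g\to0$ at a fixed level. The weights $e^{-U}$ on bounded windows, and hence $\lambda$ and $\beta$, tend uniformly to $1$. So (\ref{loc}), (\ref{A2}) and (\ref{A3}) hold with a factor $o(1)$, up to $e^{C\eta G}$. All hits and remainders are then $o(1)$.

The first step therefore gives $\|\cT\|=o(1)$. Up to $o(1)$, its clean family consists of the Gaussian means of the initial insertions, and has mass $\ell_1^\alpha\geq1$ and norm at most $C_{K,L}$. In each later step $\eta^{1/2}$ can be replaced by $o(1)$ in (\ref{rec}). By (\ref{lin}) and (\ref{mass}), there is a level $j_0(K)$ at which (\ref{cone}) holds for all $g\le g_0(K)$. It then holds at all later levels.

\step{Step 6. The last level.} At level $j_*$ the polymer has $N$ blocks. By Lemma \ref{chain} and (\ref{A3}), its normalized partition function, including all long pairs, is
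\begin{equation}\label{top}
1+O\big(N^2\eta Ge^{CN\eta G}\big).
\end{equation}
Let $\psi(t)=\E(B_t\mathcal X)$. This function is not constant on $[0,1]$, and $|\psi|<\infty$. Let $Z(\psi)$ be the partition function of $B+\psi$. The Cameron--Martin formula gives
\[
Q(e^{t\mathcal X})=e^{t^2\E\mathcal X^2/2}\,Z(t\psi)/Z(0).
\]
For small $\eta$, (\ref{top}) implies $|\Upsilon|\le1$. With (\ref{rep}) it also implies
\[
\partial\Upsilon=\Lambda_N(f)+O\big(C_N(\|\cT\|+\eta\|f\|)\big),
\]
where
\[
\Lambda_N(f)=\sum\E\big(3f(\Phi)-4f(\Phi+\psi)+f(\Phi+2\psi)\big).
\]
The sum runs over all clean terms, and $\psi$ is expressed in the units of the level.

Let $f_*=p_1(\phi(k')-\phi(k))$ on two free blocks, so that $\mu(f_*)=1$. Each of its summands in $\Lambda_N$ is a Gaussian density at $0$ times $3-4y+y^4$, for some $y\in(0,1]$. This polynomial is nonnegative and vanishes only at $y=1$. A fixed fraction of the pairs contribute at least $cN^{-Hd}$ each, so $\Lambda_N(f_*)\geq c$.

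Also $\Lambda_{Ln}(f)=\Lambda_n(\cL f)$. Take $N=1000L^m$. If $\mu(f)=0$, then (\ref{lin}) and (\ref{mass}) give $|\Lambda_N(f)|\le C_L2^{-m}\|f\|$. We apply this to $f-\mu(f)f_*$, and choose first $m=m(L)$ large and then $\eta$ small. On the cone (\ref{cone}) we obtain
\begin{equation}\label{wit}
\partial\Upsilon\geq c\,\mu(f).
\end{equation}

Given $\sigma$, choose $n\geq1$ such that $\Psi$ is a function of the background at level $j_*-n$. For large $T$ this level exceeds $j_0$. Insert (\ref{rep}) at this level in the covariance $\partial Q(\Psi)$. Replace $\Psi$ by $\|\Psi\|_\infty$ and every insertion by its modulus, and transport $n$ times without cleaning. By (\ref{B}) each transport multiplies the norm by at most $C_L$. By (\ref{top}) and (\ref{cone}), $|\partial Q(\Psi)|$ is at most $C_NC_L^n\|\Psi\|_\infty$ times the mass at level $j_*-n$. That mass is at most $2^n$ times the mass at level $j_*$, so (\ref{wit}) completes the proof. \qed

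We call $w\geq0$ a \emph{profile} if it is even and $C^1$, if $\int w=1$, and if $w$ and $\nabla w$ have Gaussian decay.

\begin{theorem}\label{T3}
Let $d\geq5$ and $0<2-Hd<\alpha_d$. There is a non-Gaussian probability measure $Q_*$ on $C([0,1],\R^d)$, depending only on $d$ and $H$, with the following property. For every profile $w$ there is $g_0>0$ such that, for $u=gw$ and $0<g\le g_0$, the law of $(T^{-H}B_{Tt})_{0\le t\le1}$ under (\ref{Q}) converges weakly to $Q_*$ as $T\to\infty$. Moreover
\[
\lim_{T\to\infty}T^{-2H}Q(|B_T|^2)=Q_*(|B_1|^2)\in(0,\infty).
\]
In particular this holds for $u=gp_\varepsilon$, for every $g>0$ and all $\varepsilon\le\varepsilon_0(g)$.
\end{theorem}

\proof The rescaled potential is $T^2u(T^Hy)$. Differentiating in $\log T$ therefore corresponds to the direction
\[
\dot u_T=2u+Hy\cdot\nabla u,\qquad\int\dot u_T=\alpha g>0 .
\]
By Theorem \ref{T2}, $\Upsilon$ increases to a finite limit $\Upsilon_\infty$. Integrating the inequality of that theorem shows that the law of the band above $\sigma$ converges in total variation, for each $\sigma>0$.

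The remaining band is uniformly small. By (\ref{A1}), the insertions $e^{\|Y\|_k/2}$ at level $j_*-n$ form a family of bounded norm. Transporting it $n$ times gives
\[
\sum_kQ(e^{\|Y\|_k/2})\le C_NC_L^n .
\]
After rescaling to $[0,1]$, the supremum of this band has mean at most $C_N(n+1)L^{-nH}$. Hence the laws of the paths converge weakly. The variables $e^{2\mathcal X}$ are uniformly integrable, because $Q(e^{3\mathcal X})$ is bounded by (\ref{top}). So the limit has $\Upsilon=\Upsilon_\infty$.

Theorem \ref{T2} also applies to $\dot u=u$. Thus $\Upsilon$ is strictly increasing in $g$, and it vanishes at $g=0$. Therefore $\Upsilon_\infty>0$. The limit is symmetric, so it is not Gaussian.

Along the curve $(ge^{-s},Te^{2s/\alpha})$ the direction is $(2/\alpha)\dot u_T-u$, which has positive integral. So $\Upsilon_\infty$ is also nonincreasing in $g$, and hence constant. Integrating Theorem \ref{T2} in $g$ shows that the limit does not depend on $g$.

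For two profiles take $g$ small and consider the curve $\big(g((1-s)w_0+sw_1),\,Te^s\big)$, $0\le s\le1$. Its direction has integral $\alpha g$. This gives $\Upsilon_\infty(w_1)\geq\Upsilon_\infty(w_0)$, and by symmetry equality. Theorem \ref{T2} along the same curve shows that the two limits coincide.

At level $j_*$, (\ref{A1}) and (\ref{top}) give $Q(e^{\|Y\|_k})\le C$. They also show that the law of $\Phi$ has a density that is close to $1$ in $L^2$ of its Gaussian law. Hence $T^{-2H}|B_T|^2$ is uniformly integrable. Since $\Phi_N-\Phi_0$ is of order $N^H$ and $N$ is large, its mean is bounded below.

Finally, by scaling, $u=gp_\varepsilon$ is equivalent to $u=g\varepsilon^{\alpha/2H}p_1$. \qed

\section*{Appendix}

\begin{lemma}\label{smooth}
Let $f$ depend on the background on a system of total length at most $100$, and let $[\psi]\le1$. On each window let $\psi_0$ be the value of $\psi$ at the left endpoint. If $\xi$ is a band containing $(\rho,2\rho]$ and $q>1$, then
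\[
|\E f(\xi+\psi)-\E f(\xi+\psi_0)|\le C_q[\psi]\,\|f(\xi+\psi_0)\|_q .
\]
If $f$ is an even function of the increments on one window, $[\psi]$ can be replaced by $[\psi]^2$. Compactly supported functions of Gevrey order $3/2$ belong to the Cameron--Martin space of $\xi$.
\end{lemma}

\proof We have $|\hat\chi(k)|=\prod_n|\mathrm{sinc}(k/4n^2)|$ and
\[
\int_1^2\log|\mathrm{sinc}(ry)|\,dr\geq-C\min\big(y^2,\log(2+|y|)\big).
\]
By Jensen's inequality the spectral density of the band $(\rho,2\rho]$ is at least $ce^{-C\sqrt{|k|}}$. A function of bounded support with $[\,\cdot\,]\le1$ has Fourier transform at most $C\exp(-c\sqrt{|k|/A_0})$. For small $A_0$ it therefore has bounded Cameron--Martin norm.

Multiply $\psi-\psi_0$, near each window, by a cutoff of Gevrey order $3/2$. This gives a Cameron--Martin element of norm $s\le C[\psi]$. The shift multiplies the law by $e^{\Xi-s^2/2}$, with $\Xi$ centered Gaussian of variance $s^2$. Now apply H\"older's inequality. In the even case $e^\Xi$ can be replaced by $\cosh\Xi$. \qed

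\begin{lemma}\label{chain}
Assume (\ref{A1}) and (\ref{A2}), and let $n=b-a$.

\noindent(i) $P_{a,b}\lesssim1$. Inserting $D$ at $q\le6$ points at mutual distance at least $2$ gives an operator $\lesssim(\eta G)^q$.

\noindent(ii) $z(a,b)-1\lesssim n\eta G$, and $P_{a,b}-P_a\e\e^*P_{b-1}\lesssim n\eta G$ for $n\geq2$.

\noindent(iii) $z(0,n)-1-\sum_{k<n}e_k\lesssim n^2\eta^2G^2$, where $e_k\lesssim\eta G$ is an even function of the increments of $\phi$ on at most three blocks.
\end{lemma}

\proof Group the blocks in pairs and write $PP=P\e\e^*P+PDP$. A run of operators of the first kind has norm at most $16e^{2\eta G}$ times scalars $z(k,k+2)=1+O(\eta Ge^{C\eta G})$. Expanding the product gives the bound $Ce^{C\eta G}(1+C\eta Ge^{C\eta G})^n\lesssim1$. This and (\ref{A2}) prove (i). Inserting cuts one at a time gives (ii).

For (iii) let $k'=\max(k-2,0)$, $e_0=z(0,1)-1$, and
\[
e_k=z(k,k+1)-1+\e^*P_{k',k}DP_k\e,\qquad k\geq1 .
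\]
Inserting $1=\e\e^*+D$ at $k$ and then at $k'$ gives $z(0,k+1)-z(0,k)-e_k\lesssim n\eta^2G^2$. \qed

By (i), enlarging a system changes $\sS(F)$ by a factor $\lesssim1$. By (\ref{A1}) this remains true with factors $e^{\|Y\|_k}$ on boundedly many added blocks. In the next two lemmas we assume (\ref{A1}) and (\ref{A2}) at level $j$, and the bounds of Theorem \ref{T1} on $\lambda_1$ and $\beta_1$.

\begin{lemma}\label{descent}
Let $S'$ be a system of level $j+1$, of length at most $100$. Let $S\subset S'$ be a system of level $j$ with boundedly many windows. Let $F\geq0$ depend on the noise of $Y$ only in $S$. Suppose that $S$, and the times at which $F$ depends on $\zeta$, are at distance at least $L/2$ from the left endpoints of $S'$, free starts excepted. Then
\[
\sS'\Big(Fe^\Delta\exp\big(L^{-H}(\sup_{S'}|\zeta|+\sup_{S'\setminus S}|Y|)\big)\Big)\le Ce^{\eta G'}\,\|\sS(F)\|_{L^{q_1}(\zeta)} .
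\]
For $S=\emptyset$ and $L\geq C_0$, the constant does not depend on $C_0$.
\end{lemma}

\proof The factor $e^\Delta$ cancels the new short pairs. For large $L$ and $y\geq0$,
\[
e^{L^{-H}y}\le2+2L^{-2}e^{y/2}.
\]
So the supremum of $|Y|$ can be replaced by a sum over single blocks. By (\ref{A1}) it costs a factor $C(1+C_0/L)$.

Consider the last window of $S'$ and fix $\zeta$. Lemma \ref{chain} bounds the operators outside $S$, and (\ref{avg}) bounds the resulting factors by $\tilde V_a\Theta$. Both $\Theta$ and $\sS(F)$ are independent of the noise of this window before $a+1$. So the conditional expectation produces $V_a'$ times a mean over $\zeta$. We repeat this for the earlier windows, moving the means outside $\sS$ by sublinearity. H\"older's inequality and (\ref{sc}) finish the proof. \qed

An \emph{observable} $F$ is a function of the increments of a path on $[0,1]$. Let $\|F\|_j^2$ be the least constant such that, for all backgrounds, $P_{-1,1}[F^2]$ and $\e^*P_{0,1}[F^2]$ have norm at most $\|F\|_j^2\,Ge^{3\eta G}$. Let $\sA F$ be the average of $F$ over the $L$ sub-blocks of a block, each rescaled to $[0,1]$.

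\begin{lemma}\label{lln}
There is a constant $c_F$, with $|c_F|\le C\|F\|_j$, such that $\|\sA F-c_F\|_{j+1}\le\frac12\|F\|_j$.
\end{lemma}

\proof Let $\|F\|_j=1$, and let $F_k$ be $F$ evaluated on $[k,k+1]$. Put
\[
m_k=\e^*P_{k-2,k+2}[F_k]\e\lesssim G^{1/2}.
\]
Split $\zeta=\zeta_1+\zeta_2$ at $\sqrt L$, and let $c_F=\E m_k(\zeta_1)$. Given $\zeta_2$, the variables $m_k(\phi+\zeta)$ are $C\sqrt L$-dependent. By Lemma \ref{smooth}, their conditional means differ from $c_F$ by $\lesssim[\phi+\zeta_2]$. Their average $\bar m$ over $0\le k<L$ therefore satisfies
\[
\|\bar m-c_F\|_{L^4(\zeta)}\lesssim L^{-1/4}+[\phi].
\]

Let $a=-L$, or let $a=0$ with a free start. Expand the square in $P_{a,L}[(\sA F-c_F)^2]\tilde V_L$. There are $O(L)$ pairs $k,k'$ within distance $6$ of each other or of $\{0,L\}$, and they contribute $\lesssim L^{-1}G\Gamma_L$. For the other pairs we cut at $k\pm2$ and $k'\pm2$. By Lemma \ref{chain} we get
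\[
(m_k-c_F)(m_{k'}-c_F)\,P_a\e\,\e^*P_{L-1}\tilde V_L,
\]
with an error $\lesssim L\eta G^2\Gamma_L$. The total is thus
\[
\lesssim\big((\bar m-c_F)^2+L^{-1}G+L\eta G^2\big)\Gamma_L .
\]
By (\ref{avg}) and (\ref{sc}), its average has norm at most $L^{-1/4}G'e^{3\eta G'}$. \qed

\begin{lemma}\label{thin}
Given $L$, $\eta$ and $v>0$, there are $M$ and $\alpha_0>0$ with the following property. Let $\alpha\le\alpha_0$ and $j\geq M$, and suppose that the construction of Theorem \ref{T1} has been carried out up to level $j$. Let $\mathsf m,\mathsf m'$ be measures on paths that assign to $|F|$ at most $\|F\|_j$, for every observable $F$. Then $\mathsf m\otimes\mathsf m'(\cK_j)\le v$, where
\[
\cK_i(x,x')=\mathrm{Leb}\big\{x'_t-x_s+y:\ s,t\in[0,1],\ |y|\le L^{-H(i-j+M)}\big\}.
\]
\end{lemma}

\proof In this proof constants may depend on $L$ and $\eta$. Let $\nu_j$ be the probability measure $\e^*P_0[\,\cdot\,]\e/z(0,1)$ with zero background. Put $\nu_i(F)=\nu_j(\sA^{j-i}F)$. Iterating Lemma \ref{lln} gives
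\[
\nu_i(|F|)\le C\|F\|_i,\qquad\|\sA^nF-\nu_i(F)\|_{i+n}\le C2^{-n}\|F\|_i .
\]
By (\ref{A1}), $\|(1+\mathrm{osc}\,x)^d\|_i\le C$. For $j-M\le i\le j$ we have $\cK_i\le C(1+\mathrm{osc}\,x)^d(1+\mathrm{osc}\,x')^d$. Hence $v_i:=\nu_i\otimes\nu_i(\cK_i)\le C$.

Let $\cK_{i,n}$ be $\cK_i$ averaged by $\sA^n$ in both variables. Applying the last display in each variable in turn gives
\begin{equation}\label{two}
\nu_{i+n}\otimes\nu_{i+n}\big(|\cK_{i,n}-v_i|\big)\le C2^{-n}.
\end{equation}
The same holds for $\mathsf m\otimes\mathsf m'$ if $i+n=j$. Subadditivity of volume gives $\cK_{i+n}\le L^{n\alpha}\cK_{i,n}$. Thus $L^{-i\alpha}v_i$ is nonincreasing.

We claim that there are $l$ and $\delta>0$ such that, for small $\alpha$,
\begin{equation}\label{gain}
v_i\geq v/8\quad\Longrightarrow\quad v_{i+l}\le L^{l\alpha}v_i-\delta .
\end{equation}
The lemma follows from this. Choose $M$ large and then $\alpha_0$ with $L^{M\alpha_0}\le2$. After $C/\delta$ applications of (\ref{gain}) we have $v_i\le v/4$ at all later levels. Then (\ref{two}), with $n$ large, gives the assertion.

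To prove (\ref{gain}) let $l=m+n$, and let $x,x'$ be independent with law $\nu_{i+l}$. Let $\pi$ be the law of $x'_t-x_s$ for $(s,t)$ uniform in $[0,1]^2$. Let $E(k)$ be the mean of $|\int_0^1e^{\mathrm ik\cdot x_t}dt|^2$.

Fix a small $\sigma\geq L^{-mH}$ and let $1\le R\le1/\sigma$. Consider the pairs of times in a common sub-block of length of order $R^{-1/H}$. The bound on oscillations gives
\[
\int E(k)e^{-|k|^2/R^2}dk=cR^d\,\E\iint e^{-R^2|x_t-x_s|^2/4}ds\,dt\geq cR^{d-1/H}\geq cR^{d/2},
\]
provided $\sigma^{-\alpha/H}\le2$. We integrate against $R^{-d/2-1}dR$ and obtain
\[
c\log(1/\sigma)\le\int E(k)(1+|k|)^{-d/2}e^{-\sigma^2|k|^2/2}dk .
\]
By the Cauchy--Schwarz inequality and Plancherel's identity,
\[
\E\|\pi*p_{\sigma^2/2}\|_2^2=c\int E(k)^2e^{-\sigma^2|k|^2/2}dk\geq c\log(1/\sigma).
\]
The squared norm is at most $C\sigma^{-d}\sup_y\pi(B(y,\sigma))$, and this supremum is at most $1$. Given $R_0$, we can therefore choose $\sigma$ so that the following event $\mathcal H$ has probability at least $\sigma^d$: some ball of radius $\sigma$ has $\pi$-measure at least $R_0\sigma^d$.

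The set measured by $\cK_{i+l}$ is a union of $L^{2m}$ pieces, indexed by pairs of sub-blocks of length $L^{-m}$. Each piece has volume at most $L^{-2m}L^{l\alpha}$ times the value of $\cK_{i,n}$ on that pair. The expected fraction of pieces with diameter larger than $\sigma$ is at most $CL^{-mH}/\sigma$.

On $\mathcal H$, a fraction at least $R_0\sigma^d$ of the pieces meet the ball. Those among them with diameter at most $\sigma$ have a union of volume at most $C\sigma^d$. We use this bound for them, and subadditivity for all other pieces. By (\ref{two}),
\[
v_{i+l}\le L^{l\alpha}\Big(v_i-v_i\big(R_0\sigma^d\mathbb P(\mathcal H)-CL^{-mH}/\sigma\big)+C2^{-n}\Big)+C\sigma^d\mathbb P(\mathcal H).
\]
Choosing $R_0$, $\sigma$, $m$ and $n$ in this order gives (\ref{gain}) with $\delta=\sigma^{2d}$. \qed

\begin{lemma}\label{contact}
Under the assumptions of Theorem \ref{T1}, if the construction has been carried out up to level $j$, then (\ref{A3}) holds at level $j$.
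\end{lemma}

\proof Take $M$ and $\alpha_0$ from Lemma \ref{thin} with $v=\eta^4$. For $j\le M$ we have $h_{IJ}\le g\ell_j^2$, and it suffices to take $g$ small.

For $j>M$ we descend to level $j-1$. There $h_{IJ}$ is bounded by at most $L^2$ functions $h$, belonging to blocks $[k,k+1]$ and $[k',k'+1]$ with $k'-k\geq L\rho-1$. We apply Lemma \ref{descent} with the windows $[k-13,k+1]$ and $[k'-13,k'+1]$.

In the first window insert $1=\e\e^*+D$ at $k-2,k-4,\dots,k-12$, and do likewise in the second. The contribution with six factors $D$ in one window is $\lesssim(\eta G)^6$. The rest is a signed sum of expressions with a cut in each window. A window that reaches a free start is clipped there and needs no cut. Keeping the last cut in each window gives
\[
\sS(h)\lesssim(\eta G)^6+\sum\mathsf m\otimes\mathsf m'(h).
\]
The sum has boundedly many terms. Each $\mathsf m$ has the form $\e^*P_{a,k+1}[\,\cdot\,]V_{k+1}$, so that $\mathsf m(|F|)\lesssim G^{1/2}\|F\|_{j-1}$. The same holds for $\mathsf m'$.

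Let $\psi$ be a compactly supported function of Gevrey order $3/2$, equal to $0$ near the first window and to $1$ near the second. By Lemma \ref{smooth}, $\zeta=\zeta^\perp+y\psi$, where $y\in\R^d$ is independent of $\zeta^\perp$ and has a bounded density. The variable $y$ only translates the second path. By (\ref{loc}),
\[
\int h\,dy\le\cK_{j-1}+C_{K,L,M}\,g .
\]
For small $g$, Lemma \ref{thin} shows that the sum above has mean $\lesssim\eta^4G$. Its $L^2(\zeta)$ norm is $\lesssim1$, so its $L^{q_1}(\zeta)$ norm is $\lesssim\eta^2G$.

We now return to level $j$, using (\ref{sc}). The total is
\[
\lesssim L^2\big(\eta^2G+\eta^6+L^{-6}(\eta G)^6\big)\lesssim L^{-3}\eta G .
\]
\qed

\end{document}
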